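# On the Restricted Isometry constant of structured random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Randomly sampled orthonormal systems, random Pauli measurements and random convolutions satisfy the Restricted Isometry Property (RIP) once their number of rows exceeds the number of degrees of freedom by several logarithmic factors. Finding the correct factors is a long-standing problem in compressed sensing.

We bound the RIP constant of all three families by one argument, with two logarithmic factors and the optimal dependence on the distortion $\delta_0$. For $s$-sparse vectors in dimension $p$, the Walsh system requires a number of rows of exact order $\delta_0^{-2}s\log s\log(3p/s)$. For $p\times p$ matrices of rank $s$, Pauli measurements require the exact order $\delta_0^{-2}ps\log p\log(3p/s)$. For partial random circulant and time-frequency matrices with $n$ rows, $n\ge C\delta_0^{-2}s\log(en)\log(3p/s)$ suffices, and this cannot be improved for time-frequency matrices over $\mathbb F_2^k$.

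## 1. Introduction

A matrix has the RIP if it nearly preserves the norm of every sparse vector. This property underlies uniform recovery guarantees in compressed sensing and high dimensional regression [8]. An $n\times p$ Gaussian matrix has it, for sparsity $s$ and distortion $\delta_0$, when $n$ is of order $\delta_0^{-2}s\log(3p/s)$. The matrices used in practice are far more structured. The main examples are sampled Fourier and Walsh matrices [6, 17], Pauli measurements in quantum tomography [9, 15], and random convolutions and time-frequency shifts [13].

The subject of this paper is the order of magnitude of the RIP constant of these matrices. For sampled orthonormal systems at fixed distortion, a series of works [6, 17, 7, 4, 11] brought the sufficient number of rows down to $s\log^2s\log p$, while $s\log s\log(p/s)$ rows are necessary for the Walsh system [2]. We recall that a recent preprint [5] closes this gap for Fourier and Hadamard matrices at fixed distortion. We could not consult it, and we treat that case as known. For Pauli measurements, the bounds we know leave the power of the logarithm between 1 and 6 [9, 15]. For circulant matrices with prescribed rows and for time-frequency matrices, they contain four logarithmic factors [13].

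We prove a bound with two logarithmic factors for all three families. For the Walsh and Pauli systems we match it from below, for all values of the sparsity and the dimension and all small distortions. This determines the number of measurements in both problems up to universal constants.

One step of our argument parallels an idea of Bachoc, Blanchard and Neuvial [1], introduced to bound post-selection inference constants. They write each vector in a Gaussian maximum as an *anchor*, taken from a family of small width, plus a short remainder. The cardinality bound is applied only to the remainders. This gives a bound of the form $\sqrt{\log p}+\delta\sqrt{s\log(p/s)}$. In [1] the RIP is an assumption, and it supplies the anchors. We use a similar decomposition to prove the RIP, so the anchors have to be constructed. We obtain them by minimizing a penalized entropy over a decreasing sequence of convex sets.

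Section 2 describes the models and the existing bounds. Section 3 contains the upper bound, the anchor decomposition and a comparison with earlier methods. Section 4 contains the lower bounds and the optimality result. The proofs are in the appendix.

## 2. Settings and notation

### 2.1 Structured random matrices

The letters $c,C$ denote positive universal constants, which may change from line to line. The Euclidean or Frobenius norm is $\|\cdot\|$. We consider three models of a random linear map $X$ with values in $\mathbb C^n$.

**Model S (sampled orthonormal system).** The vectors $a_1,\dots,a_n\in\mathbb C^p$ are i.i.d., with $\|a_i\|_\infty\le K$ and $\mathbb E|\langle a_i,\beta\rangle|^2=\|\beta\|^2$ for all $\beta\in\mathbb C^p$. In particular $K\geq1$. We set
$$X\beta=n^{-1/2}\big(\langle a_i,\beta\rangle\big)_{i\le n}.\tag{1}$$
Rows of the Fourier matrix, drawn uniformly with replacement, give $K=1$. So do rows of the Walsh matrix $((-1)^{t\cdot j})_{t,j\in\mathbb F_2^k}$, where $p=2^k$.

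**Model M (sampled matrix basis).** Here $\beta$ is a Hermitian $p\times p$ matrix, and "$s$-sparse" means "of rank at most $s$". The matrices $a_i/p$ are drawn independently and uniformly from an orthonormal basis of the Hermitian matrices, with $\|a_i\|_{op}\le K$. The map $X$ is given by (1). Necessarily $K^2\ge p$. Equality holds for Pauli measurements, where $p=2^k$ and $a_i/\sqrt p$ is a random tensor product of $k$ Pauli matrices, the identity included.

**Model C (convolution type).** The matrices $V_1,\dots,V_p\in\mathbb C^{n\times m}$ are fixed, with $\|V_j\|_{op}\le K$ and $\operatorname{tr}(V_j^*V_l)=n\mathbf 1_{j=l}$. The vector $\xi\in\mathbb R^m$ is standard Gaussian or has independent Rademacher entries. We set
$$X=n^{-1/2}(V_1\xi,\dots,V_p\xi).$$
There are two standard examples, both with $K=1$.

- *Partial circulant matrices:* $V_j\xi=(\xi_{t-j})_{t\in\Omega}$, for an arbitrary set $\Omega\subset\mathbb Z/p\mathbb Z$ of size $n$.
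- *Time-frequency matrices:* $V_{\alpha,\chi}\xi=(\chi(t)\xi_{t-\alpha})_{t\in G}$, where $G$ is an abelian group of order $n$, $\alpha\in G$ and $\chi$ is a character. Here $p=n^2$.

For $1\le s\le p$, let $\mathcal S$ be the set of $s$-sparse $\beta$ with $\|\beta\|=1$. The RIP constant is
$$\delta(X,s)=\sup_{\beta\in\mathcal S}\big|\|X\beta\|^2-1\big|.$$

### 2.2 Order of magnitude of the RIP constant

The following numbers of rows are known to give $\delta(X,s)\le\delta_0$ with high probability. The last column shows what we prove. Constants are omitted, and $s\ge2$.

| Matrix | Earlier bound | Theorem 1 |
|---|---|---|
| Fourier, Walsh | $\delta_0^{-2}\log^2(1/\delta_0)\,s\log^2(s/\delta_0)\log p$ [11]; see [5] for fixed $\delta_0$ | $\delta_0^{-2}s\log s\log(3p/s)$ |
| Pauli | $\delta_0^{-2}ps\log^6p$ [15] | $\delta_0^{-2}ps\log p\log(3p/s)$ |
| Partial circulant | $\delta_0^{-2}s\log^2s\log^2p$ [13] | $\delta_0^{-2}s\log n\log(3p/s)$ |
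| Time-frequency | $\delta_0^{-2}s\log^2s\log^2n$ [13] | $\delta_0^{-2}s\log^2n$ |

For circulant matrices with a *random* set $\Omega$, the order $s\log^2s\log p$ is obtained in [12] for bounded $\xi$. In that setting, [16] proves sparse recovery without going through the RIP.

## 3. Upper bound

### 3.1 Main result

**Theorem 1.** *Let $T^2=\log(eK^2s)$ in Models S and M. In Model C, let $T^2=\log(en)$ and assume $s\le n$. Then*
$$\mathbb E\,\delta(X,s)\le C(\sqrt v+v),\qquad v=\frac{K^2s\,T^2\log(3p/s)}{n}.$$

The quantity $v$ has three components:

- $s\log(3p/s)/n$ is the rate for sparse vectors and a matrix with independent Gaussian entries;
- $K^2$ measures the coherence of the system;
- $T^2$ is the price of the structure, which Section 4 shows to be unavoidable in each model.

### 3.2 The anchor decomposition

Theorem 1 follows from a bound on Gaussian maxima indexed by quadratic expressions. Let $\mathbb H$ be either the real space of Hermitian $d\times d$ matrices, or its diagonal subspace, identified with $\mathbb R^d$. A *density* is a positive definite element of $\mathbb H$ with trace one. We write
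$$u=I/d,\qquad D(y\|q)=\operatorname{tr}\,y(\log y-\log q).$$
Let $\mathcal D$ be a compact convex set of densities containing $u$.

**Definition.** A seminorm $N$ on $\mathbb H$ is *$\tau$-regular* if the following two conditions hold.

- The $N$-diameter of $\mathcal D$ is at most $\tau$.
- For all $q\in\mathcal D$ and $\Delta,\varepsilon>0$, the set $\{y\in\mathcal D:D(y\|q)\le\Delta\}$ is covered by at most $\exp(\tau^2\Delta/\varepsilon^2)$ sets of $N$-diameter at most $\varepsilon$.

**Proposition 2.** *Let $B$ be a symmetric bilinear map from $\mathbb H\times\mathbb H$ to a Euclidean space, with $B(u,\cdot)=0$. Let $|\cdot|$ be the square root of a nonnegative quadratic form on $\mathbb H$, with $|u|=0$. Let $b,R>0$ and $\Lambda,T\ge1$, and assume that:*

1. *$D(y\|u)\le\Lambda$ and $|y|\le R$ for all $y\in\mathcal D$;*
2. *for each $q\in\mathcal D$, the seminorm $h\mapsto\|B(q,h)\|$ is $bR$-regular;*
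3. *there is a $bT$-regular seminorm $N$ such that, for all $h,h'\in\mathcal D-\mathcal D$,*
$$\|B(h,h')\|\le\big(N(h)+N(h')\big)\big(|h|+|h'|+R/T\big).$$

*Then, for every finite nonempty $\mathcal Y\subset\mathcal D$ and a standard Gaussian vector $g$,*
$$\mathbb E\max_{y\in\mathcal Y}|\langle g,B(y,y)\rangle|\le CbRT\Big(\sqrt\Lambda+e^{-T^2}\sqrt{\log(2\,\#\mathcal Y)}\Big).\tag{2}$$

For sparse vectors we will have $\Lambda=\log(3p/s)$ and $\log\#\mathcal Y\le Cs\Lambda$. The bracket in (2) then has the two-term form of the bound in [1]. Its first term comes from the anchors. Its second term is the cardinality bound, multiplied by the relative length of the remainders.

### 3.3 Comparison with earlier chaining bounds

The proofs in [17, 15, 13] use Dudley's integral. They pay for the full entropy and the full radius $R$ at each of logarithmically many scales. In the proof of Proposition 2, one potential function distributes both quantities among the scales. Each increment is split into a linear part and a second order part. Only the linear part is affected by the number $J$ of scales, and only the second order part by $T$. The resulting factor is the sum $\sqrt J+T$, where Dudley's integral gives the product $JT$.

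Several ingredients have precedents.

- Chaining with a convex potential goes back to Talagrand [18]. It was applied to quadratic processes in [10] and by van Handel [22], who also separates linear from second order terms.
- The Euclidean norm is divided among amplitude levels in [4, 11].
- As we recall it, [5] shares one relative entropy budget among amplitude levels by mirror descent. We claim no priority for that idea.
- Our covering lemmas are variants of Maurey's empirical method and of the multiplicative update arguments in [23, 21].
- In Model C, the decoupling and self-bounding steps follow [13].

Our contribution is the nested construction of anchors. It does not truncate by amplitude, so it loses nothing in the distortion. It also applies to the operator norm, which Model C requires.

### 3.4 Applicability

In Models S and M, the variables $|\langle a_i,\beta\rangle|^2$, $\beta\in\mathcal S$, have range and variance at most $K^2s$. Bousquet's inequality [3, Theorem 12.5] therefore gives, with probability at least $1-e^{-t}$,
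$$\delta(X,s)\le2\,\mathbb E\,\delta(X,s)+C\big(\sqrt{K^2st/n}+K^2st/n\big).$$
Results that assume the RIP then hold with the sample sizes of Section 2.2. For instance, by the recovery guarantee used in [15], one random set of $Cps\log p\log(3p/s)$ Pauli measurements allows, with high probability, the recovery of all states of rank $s$ by nuclear norm minimization.

## 4. Lower bound

### 4.1 Vectors built from subspaces

The Walsh and Pauli systems have many sparse $\beta$ for which $|\langle a,\beta\rangle|^2$, as a function of the row $a$, is a normalized indicator function. These come from subspaces over $\mathbb F_2$, as in [2], and from stabilizer projectors, as in [9]. The following lemma measures the fluctuations of such a family at every sample size.

**Lemma 3.** *Let $W_1,\dots,W_M$, $M\ge2$, be events of probability $\mu>0$ whose pairwise intersections have probability at most $\mu/2$. Let $P_n$ be the empirical measure of $n$ independent draws. Then*
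$$\mathbb E\max_{l\le M}\Big|\frac{P_n(W_l)}{\mu}-1\Big|\ge c\min\Big(1,\sqrt{\frac{\log M}{n\mu}}\Big).$$

### 4.2 Matching lower bounds

**Proposition 4.** *Let $v$ be as in Theorem 1 and let $k\ge1$.*

*(a) For the Walsh system with $2\le s\le p=2^k$, we have $\mathbb E\,\delta(X,s)\ge c\min(1,\sqrt v)$.*

*(b) The same inequality holds for Pauli measurements with $1\le s\le p=2^k$.*

*(c) For the time-frequency matrix over $G=\mathbb F_2^k$ with Gaussian $\xi$, and for $4\le s\le cn/\log^2n$, we have $\mathbb E\,\delta(X,s)\ge c\sqrt{s\log s\log n/n}$.*

Combining this with Theorem 1 gives the following statement.

**Corollary 5 (Optimality of the upper bound).** *There is a universal $c_0>0$ such that, for $0<\delta_0\le c_0$, the least $n$ with $\mathbb E\,\delta(X,s)\le\delta_0$ equals, up to universal constant factors,*
$$\delta_0^{-2}\,s\log s\,\log(3p/s)\qquad\text{for the Walsh system, }2\le s\le p,$$
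$$\delta_0^{-2}\,ps\log p\,\log(3p/s)\qquad\text{for Pauli measurements, }1\le s\le p.$$
*In the setting of Proposition 4(c), if $s\ge n^\lambda$ for some $\lambda>0$, then $\mathbb E\,\delta(X,s)$ is of order $\sqrt{s/n}\,\log n$, with constants depending only on $\lambda$.*

## 5. Concluding remarks

We have bounded the RIP constant in three models of structured random matrices, and shown that each model contains a natural example attaining the bound. For pure quantum states, for instance, the RIP requires a number of random Pauli measurements of exact order $p\log^2p$.

Our lower bounds rely on the large number of subgroups of $\mathbb F_2^k$. We do not prove optimality for the Fourier matrix of a cyclic group, for circulant matrices, or for time-frequency matrices over cyclic groups. In those cases it remains possible that $s\log p$ rows suffice. Proposition 4 shows that a proof would have to use more than the assumptions of Models S and C.

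# Appendix

## A. Gaussian and entropy inequalities

Below, $g$ is a standard Gaussian vector and $\sigma$ is a Rademacher vector. Both are independent of everything else. Maxima run over finite families. We use the following classical facts.

**(F1) Symmetrization** [14]. For i.i.d. $a_i$ and bounded functions $\phi$, write $\bar\phi=\phi-\mathbb E\phi(a_1)$. Then
$$\tfrac12\,\mathbb E\max_\phi\Big|\sum_i\sigma_i\bar\phi(a_i)\Big|\le\mathbb E\max_\phi\Big|\sum_i\bar\phi(a_i)\Big|\le\sqrt{2\pi}\;\mathbb E\max_\phi\Big|\sum_ig_i\phi(a_i)\Big|.$$

**(F2) Cardinality bound and minoration** [14, 18]. For vectors $x_1,\dots,x_M$,
$$\mathbb E\max_l|\langle g,x_l\rangle|\le\sqrt{2\log(2M)}\,\max_l\|x_l\|.$$
If their pairwise distances are at least $\rho$, then $\mathbb E\max_l\langle g,x_l\rangle\ge c\rho\sqrt{\log M}$ (Sudakov). If also $\|x_l\|_\infty\le1$, then $\mathbb E\max_l\langle\sigma,x_l\rangle\ge c\min(\rho\sqrt{\log M},\rho^2)$ (Talagrand).

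**(F3) Concentration** [3]. If $\xi$ is Gaussian or Rademacher and $\phi$ is convex and $L$-Lipschitz, then $\mathbb P(|\phi(\xi)-\mathbb E\phi(\xi)|>Lt)\le Ce^{-ct^2}$.

**(F4) Decoupling** [8, 13]. For such $\xi$ and real symmetric matrices $A$,
$$\mathbb E\max_A|\xi^tA\xi-\operatorname{tr}A|\le C\,\mathbb E\max_A|g^tA\xi|.$$
For Gaussian $\xi$ the reverse inequality holds with constant 1, because the processes $\xi^tA\xi-g^tAg$ and $2g^tA\xi$ have the same law.

**(F5) Type 2** [14, 19]. For $r\ge2$, the $L_r$ norm and the Schatten $r$-norm satisfy
$$\mathbb E\Big\|\sum_l\sigma_lx_l\Big\|_r\le C\sqrt r\Big(\sum_l\|x_l\|_r^2\Big)^{1/2}.$$

**(F6) Pinsker and Fano** [3]. Probability vectors satisfy $\|y-q\|_1^2\le2D(y\|q)$. Suppose that $D(y_l\|q)\le\Delta$ for $l\le M$, and that each $y_l$ is identified from $L$ independent draws with probability at least $3/4$. Then $\frac34\log M\le L\Delta+\log2$.

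**(F7) Trace inequalities** (Gibbs, Golden–Thompson and Lieb; see [20]). For densities $y,q$ and Hermitian $A,A_i$,
$$\operatorname{tr}(Ay)\le D(y\|q)+\log\operatorname{tr}e^{\log q+A},\qquad\operatorname{tr}e^{\log q+A}\le\operatorname{tr}(qe^A),$$
$$\mathbb E\operatorname{tr}e^{\log q+\sum_ig_iA_i}\le\operatorname{tr}e^{\log q+\frac12\sum_iA_i^2}.$$

## B. Proofs

### B.1 Proof of Proposition 2

Write $Q(y)=B(y,y)$ and define the potential
$$F(y)=D(y\|u)+\Lambda|y|^2/R^2.$$
It is smooth and strictly convex on $\mathcal D$, with values in $[0,2\Lambda]$, and $F(u)=0$. If $q$ minimizes $F$ over a closed convex set $\mathcal C\subset\mathcal D$, then
$$D(z\|q)+\Lambda|z-q|^2/R^2\le F(z)-F(q)\qquad(z\in\mathcal C).\tag{3}$$
Indeed, the left side equals $F(z)-F(q)-\langle\nabla F(q),z-q\rangle$, and this inner product is nonnegative.

By intersecting covers, we also see that a maximum of $\tau_i$-regular seminorms is $(\sum_i\tau_i^2)^{1/2}$-regular.

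**Step 1: construction of the anchors.** Let $\varepsilon_j=8^{-j}$ and fix $y\in\mathcal D$. We construct closed convex sets $\mathcal D=\mathcal C_0\supset\mathcal C_1\supset\cdots$, all containing $y$. Let $q_j$ be the minimizer of $F$ over $\mathcal C_j$, so that $q_0=u$.

Put $N_{-1}=0$. Given $\mathcal C_j$, define
$$N_j(h)=\max\Big\{\frac{N_{j-1}(h)}2,\ \frac{N(h)}{bT},\ \frac{\|B(q_j,h)\|}{bR}\Big\}.$$
Since $\frac34+1+1\le3$, induction shows that $N_j$ is $\sqrt3$-regular. For each integer $l\ge1$, consider the slice
$$\mathcal C_j(l)=\{z\in\mathcal C_j:F(z)\le F(q_j)+l\varepsilon_j^2\}.$$
By (3), its points satisfy $D(z\|q_j)\le l\varepsilon_j^2$. It therefore has an $\varepsilon_j$-net for $N_j$ with at most $e^{3l}$ points. We fix such a net as a function of $(j,\mathcal C_j,N_j,l)$ only.

Let $l_j$ be the least $l\ge1$ such that $\mathcal C_j(l)$ contains a point within $N_j$-distance $\varepsilon_j$ of $y$. It exists because $y\in\mathcal C_j(l)$ for large $l$. Choose a point $z_j$ of the corresponding net with $N_j(y-z_j)\le2\varepsilon_j$, and set
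$$\mathcal C_{j+1}=\{z\in\mathcal C_j:N_j(z-z_j)\le2\varepsilon_j\}.$$
This set contains $y$, and
$$\text{the $N_j$-diameter of $\mathcal C_{j+1}$ is at most }4\varepsilon_j.\tag{4}$$
The points $q_0,\dots,q_{j+1}$ depend on $y$ only through the *word* $(l_0,z_0,\dots,l_j,z_j)$. The anchor of $y$ is $q_J$, where $J=\lceil T^2\rceil$.

**Step 2: two telescoping sums.** Both $y$ and $q_{j+2}$ lie in $\mathcal C_{j+2}\subset\mathcal C_j$. By (4),
$$N_j(y-q_{j+2})\le2N_{j+1}(y-q_{j+2})\le8\varepsilon_{j+1}=\varepsilon_j.$$
The minimality of $l_j$ thus gives $l_j\varepsilon_j^2\le\varepsilon_j^2+F(q_{j+2})-F(q_j)$. The sequence $F(q_j)$ is nondecreasing in $[0,2\Lambda]$, so $\sum_jl_j\varepsilon_j^2\le2+4\Lambda\le6\Lambda$.

Put $L_j=l_0+\dots+l_j$ and $h_j=q_{j+1}-q_j$. Then
$$\sum_j\varepsilon_j^2L_j\le\frac{64}{63}\sum_jl_j\varepsilon_j^2\le7\Lambda,\qquad\sum_j|h_j|^2\le2R^2.\tag{5}$$
The second inequality follows by summing (3) with $\mathcal C=\mathcal C_j$ and $z=q_{j+1}$.

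**Step 3: length of the increments.** With the conventions $q_{-1}=u$ and $h_{-1}=0$, we have
$$x_j:=Q(q_{j+1})-Q(q_j)=2B(q_{j-1},h_j)+2B(h_{j-1},h_j)+B(h_j,h_j).$$
For $j\ge1$, both $q_j$ and $q_{j+1}$ lie in $\mathcal C_j$, so (4) gives
$$\|B(q_{j-1},h_j)\|\le32\,bR\varepsilon_j,\qquad N(h_j)\le32\,bT\varepsilon_j.$$
These bounds also hold for $j=0$, since $B(u,\cdot)=0$ and $\mathcal D$ has $N$-diameter at most $bT$. Assumption 3 now yields
$$\|x_j\|\le Cb\,\varepsilon_jw_j,\qquad w_j=R+T(|h_{j-1}|+|h_j|).\tag{6}$$
By (5), $\sum_{j<J}w_j^2\le CR^2(J+T^2)\le CR^2T^2$.

Since $y\in\mathcal C_J$, the same computation applies at $j=J$ with $y$ in place of $q_{J+1}$. Using $|y-q_J|\le2R$, we obtain
$$\|Q(y)-Q(q_J)\|\le CbRT\,8^{-J}\le CbRTe^{-T^2}.\tag{7}$$

**Step 4: width of the anchors.** Consider all words, of all lengths, that arise as $y$ varies. Each word determines its last increment $x_j$ and the number $L_j$. Given a prefix and the next integer $l$, there are at most $e^{3l}$ choices for the next net point. Hence
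$$\sum_{\text{words}}e^{-5L_j}\le\sum_{j\ge0}\Big(\sum_{l\ge1}e^{-2l}\Big)^{j+1}\le\frac12.$$
Let $\zeta$ be the supremum of $\big(|\langle g,x_j\rangle|/\|x_j\|-\sqrt{10L_j}\big)_+$ over the words with $x_j\ne0$. A union bound gives $\mathbb P(\zeta>t)\le e^{-t^2/2}$, so $\mathbb E\zeta\le2$.

We have $Q(q_0)=0$ and $L_j\ge1$. By (6), the Cauchy–Schwarz inequality and (5), simultaneously for all $y$,
$$|\langle g,Q(q_J)\rangle|\le(\sqrt{10}+\zeta)\sum_{j<J}\|x_j\|\sqrt{L_j}\le C(1+\zeta)\,b\Big(\sum_{j<J}w_j^2\Big)^{1/2}\Big(\sum_{j<J}\varepsilon_j^2L_j\Big)^{1/2}\le C(1+\zeta)\,bRT\sqrt\Lambda.$$
Taking expectations gives the first term of (2). The second term is the cardinality bound of (F2), applied to the remainders (7) for $y\in\mathcal Y$. ∎

### B.2 Two covering lemmas

**Lemma 6.** *Let $\mathbb H=\mathbb R^d$. Suppose that a seminorm $N$ satisfies $\mathbb E\,N(\sum_{l\le L}\sigma_le_{j_l})\le\tau\sqrt L$ for all $L$ and all basis vectors $e_{j_1},\dots,e_{j_L}$, repetitions allowed. Then $N$ is $C\tau$-regular.*

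*Proof.* The case $L=1$ gives $N\le\tau\|\cdot\|_1$, so $\mathcal D$ has diameter at most $2\tau$. By Pinsker's inequality, the set $\{D(\cdot\|q)\le\Delta\}$ has diameter at most $\tau\sqrt{8\Delta}$. We may thus assume $\varepsilon<2\tau$ and $\varepsilon^2<8\tau^2\Delta$, as otherwise one set suffices.

Let $y_1,\dots,y_M$ be points of this set with pairwise distances larger than $\varepsilon/2$. Take $L=\lceil(32\tau/\varepsilon)^2\rceil$ independent draws from $y_l$, and let $\hat y$ be their empirical distribution. By symmetrization,
$$\mathbb E\,N(\hat y-y_l)\le2\tau/\sqrt L\le\varepsilon/16.$$
With probability at least $3/4$ we have $N(\hat y-y_l)\le\varepsilon/4$, and this identifies $l$. By (F6),
$$\tfrac34\log M\le L\Delta+\log2\le C\tau^2\Delta/\varepsilon^2.$$
The balls of radius $\varepsilon/2$ around a maximal such family form the required cover. ∎

**Lemma 7.** *Let $A_1,\dots,A_M$ be Hermitian with $\|A_i\|_{op}\le1$, and let $\theta_i$ be real numbers with $\sum_i\theta_i^2\le1$.*

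*(a) The seminorm $h\mapsto\big(\sum_i\theta_i^2(\operatorname{tr}A_ih)^2\big)^{1/2}$ is $C$-regular.*

*(b) The seminorm $h\mapsto\max_i|\operatorname{tr}A_ih|$ is $C\sqrt{\log(2M+1)}$-regular.*

*Proof.* In both cases $\mathcal D$ has diameter at most 2.

(a) Put $\tilde A_i=A_i-\operatorname{tr}(A_iq)I$, so that $\|\tilde A_i\|_{op}\le2$, and put $\Gamma=\sum_ig_i\theta_i\tilde A_i$. The Gaussian process $y\mapsto\operatorname{tr}(\Gamma y)$ on $\mathcal D$ has the given seminorm as its canonical metric. For $\lambda>0$, (F7) and Jensen's inequality give
$$\lambda\,\mathbb E\sup_{D(y\|q)\le\Delta}\operatorname{tr}(\Gamma y)\le\Delta+\log\mathbb E\operatorname{tr}e^{\log q+\lambda\Gamma}\le\Delta+2\lambda^2.$$
The expected supremum is therefore at most $\sqrt{8\Delta}$. Sudakov's minoration gives the covering bound.

(b) Let $D(y\|q)\le\Delta$ and $\lambda=\varepsilon/2$. Start from $z=q$. As long as some $A\in\{\pm A_i\}$ has $\operatorname{tr}A(y-z)>\lambda$, replace $z$ by $z'=e^{\log z+\lambda A}/\operatorname{tr}e^{\log z+\lambda A}$. By (F7) and Hoeffding's lemma,
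$$\log\operatorname{tr}e^{\log z+\lambda A}\le\lambda\operatorname{tr}(Az)+\lambda^2/2.$$
Consequently $D(y\|z')\le D(y\|z)-\lambda^2/2$. The procedure stops after at most $8\Delta/\varepsilon^2$ steps, at a point within distance $\varepsilon/2$ of $y$. There are at most $(2M+1)^{8\Delta/\varepsilon^2}$ possible final points. ∎

### B.3 Proof of Theorem 1

Put $\Lambda=\log(3p/s)$ and $b_0=K\sqrt{8s}$. For matrices, $\|\cdot\|_1$ denotes the nuclear norm.

**Step 1: reduction to a finite set.** Let $\mathcal S_0\subset\mathcal S$ be a $\frac16$-net of $\mathcal S$. By the volume bound we can take $\log\#\mathcal S_0\le Cs\Lambda$ for vectors. For matrices we can take $\log\#\mathcal S_0\le Cps$: write $\beta=U\operatorname{diag}(\lambda)U^*$, and discretize $U\in\mathbb C^{p\times s}$ in operator norm and $\lambda$ in Euclidean norm. Put
$$\mathcal G=\{(\beta\pm\beta')/2:\beta,\beta'\in\mathcal S_0\}\subset\operatorname{conv}\mathcal S.$$

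Let $Z$ be a symmetric real bilinear form, and let $Z^*=\sup_{\mathcal S\times\mathcal S}|Z|$. A difference of two elements of $\mathcal S$ is a sum of two orthogonal $s$-sparse elements. Hence $Z^*\le\max_{\mathcal S_0\times\mathcal S_0}|Z|+\frac{\sqrt2}3Z^*$. By polarization,
$$\sup_{\beta\in\mathcal S}|Z(\beta,\beta)|\le4\max_{\gamma\in\mathcal G}|Z(\gamma,\gamma)|.\tag{8}$$

**Step 2: passage to densities.** For vectors, let $\mathbb H=\mathbb R^{4p}$, with coordinates indexed by $j\le p$ and $\omega\in\{\pm1,\pm\mathrm i\}$, and set
$$\pi(y)=\sqrt{8s}\sum_{j,\omega}\omega\,y_{j,\omega}\,e_j.$$
For matrices, let $\mathbb H$ be the Hermitian matrices of size $2p$, and set $\pi(y)=\sqrt{8s}\,(y_{11}-y_{22})$, where $y_{11},y_{22}$ are the diagonal blocks. In both cases $d\le4p$ and $\pi(u)=0$.

Each $\gamma\in\mathcal G$ satisfies $\|\gamma\|\le1$ and $\|\gamma\|_1\le\sqrt s$. Let $z\in\mathbb H$ consist of the positive and negative parts of $\gamma$; for vectors, take those of its real and imaginary parts. Then $z$ is positive semidefinite, $\|z\|\le1$ and $\operatorname{tr}z\le\sqrt{2s}$. For a suitable $\kappa\in[\frac12,1]$, the element $y=z/\sqrt{8s}+\kappa u$ is thus a density with $\pi(y)=\gamma$. By Jensen's inequality,
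$$D(y\|u)\le\log(d\operatorname{tr}y^2)\le2\log\big(1+\sqrt{p/(2s)}\big)\le\Lambda.$$
Let $\mathcal Y$ be the set of these densities. It lies in the compact convex set
$$\mathcal D_0=\{y\in\mathbb H:\ y\succeq u/2,\ \operatorname{tr}y=1,\ D(y\|u)\le\Lambda\}.$$
In all three models, the choice of $T$ gives
$$e^{-T^2}\sqrt{\log(2\,\#\mathcal Y)}\le C\sqrt\Lambda.\tag{9}$$
Here we use $K^2\ge p$ in Model M and $s\le n$ in Model C.

**Step 3: Models S and M.** Write $\delta=\delta(X,s)$ and condition on the $a_i$. Put $f_y(i)=\langle a_i,\pi(y)\rangle$, so that $\|f_y\|_\infty\le b_0\|y\|_1$. The $L_r$ norms below refer to the uniform probability on $\{1,\dots,n\}$. Define
$$B(y,y')=n^{-1/2}\big(\operatorname{Re}f_y(i)\overline{f_{y'}(i)}\big)_{i\le n},\qquad|y|=\|f_y\|_{L_2},\qquad R=\sqrt{1+\delta},$$
and $\mathcal D=\{y\in\mathcal D_0:|y|\le R\}$. Since $|y|=\|X\pi(y)\|$ and $\mathcal G\subset\operatorname{conv}\mathcal S$, we have $\mathcal Y\subset\mathcal D$. Assumption 1 of Proposition 2 holds. We check the other two with $b=Cb_0$.

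*Model S.* For $q\in\mathcal D$ and a basis vector $e_l$ of $\mathbb H$, we have $\|B(q,e_l)\|\le b_0R$. The seminorm $\|B(q,\cdot)\|$ is Euclidean, so Lemma 6 applies with $\tau=b_0R$. This is Assumption 2.

Next let $r=2T^2$, and note that $\log(2b_0T)\le r$. For $h,h'\in\mathcal D-\mathcal D$, put $x=|h'|+R/T\ge1/T$. Hölder's inequality gives
$$\|B(h,h')\|\le\|f_h\|_{L_{2r}}\,|h'|^{1-1/r}(2b_0)^{1/r}\le\|f_h\|_{L_{2r}}\,x\,(2b_0/x)^{1/r}\le3\,\|f_h\|_{L_{2r}}\,x.$$
By (F5) and Lemma 6, the seminorm $N(h)=3\|f_h\|_{L_{2r}}$ is $Cb_0T$-regular. This is Assumption 3.

*Model M.* Here $f_y(i)=b_0\operatorname{tr}(A_iy)$, where $A_i=\operatorname{diag}(a_i,-a_i)/K$. Lemma 7(a), with $\theta_i=f_q(i)/(R\sqrt n)$, gives Assumption 2. For Assumption 3 take $N(h)=\|f_h\|_\infty$. There are at most $p^2$ distinct $A_i$, and $T^2\ge\log(ep)$, so $N$ is $Cb_0T$-regular by Lemma 7(b).

In both models, (8), (F1), Proposition 2 and (9) give
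$$\mathbb E\,\delta\le\frac C{\sqrt n}\,\mathbb E\max_{y\in\mathcal Y}|\langle g,B(y,y)\rangle|\le C\sqrt v\;\mathbb ER\le C\sqrt v\,\sqrt{1+\mathbb E\,\delta}.$$
Since $\delta$ is bounded, this implies $\mathbb E\,\delta\le C(\sqrt v+v)$.

**Step 4: Model C.** We prove the bound for a larger class. For a family $V=(V_1,\dots,V_p)$ of complex matrices of equal size with $m$ columns, write $V(\beta)=\sum_j\beta_jV_j$. Let $\mathcal V$ be the class of families such that, for all $j$ and $\beta$,
$$\|V_j\|_{op}\le K,\qquad\operatorname{rank}V_j\le n,\qquad\|V(\beta)\|^2\le n\|\beta\|^2.$$
Define
$$\delta_V=\frac1n\sup_{\beta\in\mathcal S}\Big|\|V(\beta)\xi\|^2-\|V(\beta)\|^2\Big|,\qquad\rho_V=\frac1{\sqrt n}\sup_{\beta\in\mathcal S}\|V(\beta)\xi\|,\qquad\bar\delta=\sup_{V\in\mathcal V}\mathbb E\,\delta_V.$$
The family of Model C belongs to $\mathcal V$ and has $\delta_V=\delta(X,s)$, so it suffices to bound $\bar\delta$. Since $\rho_V^2\le n^{-1}\sum_j\|V_j\xi\|^2$, we have $\bar\delta\le p+1<\infty$. Moreover $\mathbb E\rho_V\le\sqrt{1+\bar\delta}$ for every $V\in\mathcal V$.

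Fix $V\in\mathcal V$. For each $j$, the family $V^{(j)}=(V_l^*V_j/K)_{l\le p}$ also belongs to $\mathcal V$, because $V^{(j)}(\beta)=V(\bar\beta)^*V_j/K$. Put
$$R=\max\{1,\rho_V,\rho_{V^{(1)}},\dots,\rho_{V^{(p)}}\}.$$
Each term is a convex function of $\xi$ with Lipschitz constant at most $K\sqrt{s/n}$. Also $\log(2p)\le\log s+\Lambda\le T^2\Lambda$. By (F3) and a union bound,
$$\mathbb ER\le\sqrt{1+\bar\delta}+CK\sqrt{s\log(2p)/n}\le\sqrt{1+\bar\delta}+C\sqrt v.\tag{10}$$

Condition on $\xi$, write $H_y=V(\pi(y))$, and define
$$B(y,y')=\frac1{2\sqrt n}\operatorname{Re}\big(H_y^*H_{y'}+H_{y'}^*H_y\big)\xi,\qquad|y|=\frac{\|H_y\xi\|}{\sqrt n},\qquad N(y)=\|H_y\|_{op},$$
$$\mathcal D=\big\{y\in\mathcal D_0:\ |y|\le R,\ \ \|H_y^*V_j\xi\|\le KR\sqrt n\ \text{ for all }j\big\}.$$
The set $\mathcal D$ is compact and convex. It contains $\mathcal Y$, by the definition of $R$ and the invariance of $\mathcal S$ under conjugation.

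For a basis vector $e_l$ of $\mathbb H$, the matrix $H_{e_l}$ has the form $\sqrt{8s}\,\omega V_j$. The two constraints defining $\mathcal D$ therefore give $\|B(q,e_l)\|\le b_0R$ for $q\in\mathcal D$. Lemma 6 yields Assumption 2.

Next, $\|B(h,h')\|\le\frac12\big(N(h)|h'|+N(h')|h|\big)$. For $r=2T^2$, the Schatten $r$-norm dominates the operator norm, and its value at $H_{e_l}$ is at most $n^{1/r}b_0\le2b_0$. By (F5) and Lemma 6, $N$ is $Cb_0T$-regular. This is Assumption 3.

We now apply (8), then (F4) to the matrices $n^{-1}\operatorname{Re}H_y^*H_y$, then Proposition 2 with (9) and (10):
$$\mathbb E\,\delta_V\le\frac C{\sqrt n}\,\mathbb E\max_{y\in\mathcal Y}|\langle g,B(y,y)\rangle|\le C\sqrt v\,\big(\sqrt{1+\bar\delta}+\sqrt v\big).$$
Taking the supremum over $V$ and solving for $\bar\delta$ gives $\bar\delta\le C(\sqrt v+v)$. ∎

### B.4 Proof of Lemma 3

Let $t_1,\dots,t_n$ be the sample, and put $n_0=\lceil24\log M/\mu\rceil$. First let $n\ge n_0$.

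Each symmetric difference $W_l\triangle W_{l'}$, $l\ne l'$, has probability at least $\mu$. By Chernoff's bound, it contains fewer than $n\mu/2$ sample points with probability at most $e^{-n\mu/8}\le M^{-3}$. Hence, with probability at least $3/4$, the vectors $(\mathbf 1_{W_l}(t_i)-\mu)_{i\le n}\in[-1,1]^n$ have pairwise distances at least $\sqrt{n\mu/2}\ge\sqrt{\log M}$. Talagrand's minoration in (F2) and the left inequality in (F1) give
$$\mathbb E\max_ln|P_n(W_l)-\mu|\ge c\sqrt{n\mu\log M},$$
which is the claim.

The expectation in the lemma is nonincreasing in $n$, because $P_n$ is the average of its leave-one-out versions. For $n<n_0$ it is thus at least its value at $n_0$, which is at least $c$. ∎

### B.5 Proof of Proposition 4

We use repeatedly that two distinct affine subspaces over $\mathbb F_2$ of equal dimension share at most half of their points.

**(a)** Let $r=\lfloor\log_2s\rfloor$ and $\mu=2^{-r}$. Consider an affine subspace $W=t_0+U^\perp$ of $\mathbb F_2^k$, with $\dim U=r$. The vector $\beta_j=2^{-r/2}(-1)^{t_0\cdot j}\mathbf 1_U(j)$ belongs to $\mathcal S$. Its squared inner product with row $t$ of the Walsh matrix is $\mathbf 1_W(t)/\mu$, so $\|X\beta\|^2=P_n(W)/\mu$.

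The graphs of affine maps $\mathbb F_2^{k-r}\to\mathbb F_2^r$ provide $M=2^{r(k-r+1)}$ such subspaces. Since $\log M\ge c\log(es)\log(3p/s)$ and $1/\mu\ge s/2$, Lemma 3 gives the claim.

**(b)** Index the Pauli matrices by $\mathbb F_2^{2k}$ in the usual way. Products correspond to sums, up to a phase, and commutation corresponds to symplectic orthogonality. Let $r=\max(1,k-\lfloor\log_2s\rfloor)$ and $\mu=2^{r-2k}$.

Let $W$ be an isotropic subspace of dimension $r$, and let $P_1,\dots,P_r$ be the Pauli matrices of a basis of $W$. Then
$$\Pi=\prod_{l\le r}\frac{I+P_l}2=2^{-r}\sum_{P\in W}\pm P$$
is an orthogonal projector of rank $2^{k-r}\in[s/2,s]$. Thus $\beta=2^{-(k-r)/2}\Pi$ belongs to $\mathcal S$, and $\langle\sqrt p\,P,\beta\rangle^2=\mathbf 1_W(P)/\mu$.

Counting ordered bases shows that the number of such subspaces is
$$M=\prod_{i=0}^{r-1}\frac{2^{2k-i}-2^i}{2^r-2^i}\ge\prod_{i=0}^{r-1}2^{2k-i-r}\ge2^{rk/2}.$$
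Hence $\log M\ge c\log(eps)\log(3p/s)$, while $1/\mu\ge ps/2$. Lemma 3 gives the claim.

**(c)** Write $V_{\alpha,\eta}\xi=((-1)^{\eta\cdot t}\xi_{t+\alpha})_t$ for $\alpha,\eta\in\mathbb F_2^k$. These real orthogonal matrices satisfy
$$V_{\alpha,\eta}V_{\alpha',\eta'}=(-1)^{\alpha\cdot\eta'}V_{\alpha+\alpha',\eta+\eta'}.$$
Let $r=\lfloor\log_4s\rfloor\in[1,k/2]$ and $\mu=4^{-r}$. Take $M=2^{r(k-r)}$ distinct subspaces $U_l\subset\mathbb F_2^k$ of dimension $r$. For each $l$, choose a subspace $U_l'\subset U_l^\perp$ of dimension $r$, and put $W_l=U_l\times U_l'$.

The matrices indexed by $W_l$ form a group. Their average $\Pi_l$ is therefore a real orthogonal projector, and its trace is $\mu n$. The vector $\beta=2^{-r}\mathbf 1_{W_l}$ belongs to $\mathcal S$, and
$$\|X\beta\|^2-1=\frac{\xi^t\Pi_l\xi-\operatorname{tr}\Pi_l}{\mu n}.$$
For $l\ne l'$ we have $\operatorname{tr}(\Pi_l\Pi_{l'})=\mu^2n\,\#(W_l\cap W_{l'})\le\mu n/2$. Hence $\|\Pi_l-\Pi_{l'}\|^2\ge\mu n$, while $\|\Pi_l-\Pi_{l'}\|_{op}\le1$.

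We have $\log M\le k^2$ and $\mu n\ge n/s$. The assumption on $s$ thus makes $\mu n/\log M$ larger than any prescribed universal constant. By (F3) and a union bound, with probability at least $1/2$ the vectors $\Pi_l\xi$ have pairwise distances at least $\sqrt{\mu n}/2$. The reverse inequality in (F4) and Sudakov's minoration give
$$\mathbb E\,\delta(X,s)\ge\frac{\mathbb E\max_l|g^t\Pi_l\xi|}{\mu n}\ge c\sqrt{\frac{\log M}{\mu n}}\ge c\sqrt{\frac{s\log s\log n}n}.\qquad∎$$

## References

[1] F. Bachoc, G. Blanchard and P. Neuvial. On the post selection inference constant under restricted isometry properties. arXiv:1804.07566, 2018.

[2] J. Błasiok, P. Lopatto, K. Luh, J. Marcinek and S. Rao. An improved lower bound for sparse reconstruction from subsampled Walsh matrices. *Discrete Analysis*, 2023.

[3] S. Boucheron, G. Lugosi and P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.

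[4] J. Bourgain. An improved estimate in the restricted isometry problem. In *Geometric Aspects of Functional Analysis*, Springer, 2014.

[5] W. Burstein, A. Iosevich and B. Krause. Preprint on restricted isometry of sampled Fourier and Hadamard matrices via entropic descent, 2026. Cited from memory; the attribution and statement are unverified. No proof above depends on it.

[6] E. Candès and T. Tao. Near-optimal signal recovery from random projections: universal encoding strategies? *IEEE Trans. Inform. Theory* 52, 2006.

[7] M. Cheraghchi, V. Guruswami and A. Velingker. Restricted isometry of Fourier matrices and list decodability of random linear codes. *SIAM J. Comput.* 42, 2013.

[8] S. Foucart and H. Rauhut. *A Mathematical Introduction to Compressive Sensing*. Birkhäuser, 2013.

[9] D. Gross. Recovering low-rank matrices from few coefficients in any basis. *IEEE Trans. Inform. Theory* 57, 2011.

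[10] O. Guédon, S. Mendelson, A. Pajor and N. Tomczak-Jaegermann. Majorizing measures and proportional subsets of bounded orthonormal systems. *Rev. Mat. Iberoam.* 24, 2008.

[11] I. Haviv and O. Regev. The restricted isometry property of subsampled Fourier matrices. In *Geometric Aspects of Functional Analysis*, Springer, 2017.

[12] M. Huang, Y. Pang and Z. Xu. Improved bounds for the RIP of subsampled circulant matrices. arXiv preprint, 2018.

[13] F. Krahmer, S. Mendelson and H. Rauhut. Suprema of chaos processes and the restricted isometry property. *Comm. Pure Appl. Math.* 67, 2014.

[14] M. Ledoux and M. Talagrand. *Probability in Banach Spaces*. Springer, 1991.

[15] Y.-K. Liu. Universal low-rank matrix recovery from Pauli measurements. In *Advances in Neural Information Processing Systems* 24, 2011.

[16] S. Mendelson, H. Rauhut and R. Ward. Improved bounds for sparse recovery from subsampled random convolutions. *Ann. Appl. Probab.* 28, 2018.

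[17] M. Rudelson and R. Vershynin. On sparse reconstruction from Fourier and Gaussian measurements. *Comm. Pure Appl. Math.* 61, 2008.

[18] M. Talagrand. *Upper and Lower Bounds for Stochastic Processes*. Springer, 2014.

[19] N. Tomczak-Jaegermann. The moduli of smoothness and convexity and the Rademacher averages of trace classes $S_p$. *Studia Math.* 50, 1974.

[20] J. Tropp. An introduction to matrix concentration inequalities. *Found. Trends Mach. Learn.* 8, 2015.

[21] K. Tsuda, G. Rätsch and M. Warmuth. Matrix exponentiated gradient updates for on-line learning and Bregman projection. *J. Mach. Learn. Res.* 6, 2005.

[22] R. van Handel. Chaining, interpolation and convexity II: the contraction principle. *Ann. Probab.* 46, 2018.

[23] T. Zhang. Covering number bounds of certain regularized linear function classes. *J. Mach. Learn. Res.* 2, 2002.
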